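\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newlist{paragraphlist}{enumerate}{1}
\setlist[paragraphlist,1]{leftmargin=*,label={\bfseries \arabic*}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\ch{{\cal H}}
\def\eps{\varepsilon}
\def\pt{\partial}
\def\fm{\mathfrak{m}}
\def\qed{ Q.E.D.}
\DeclareMathOperator{\tr}{tr}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Nearby cycles and limits of intrinsic volumes of Riemannian manifolds with curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let closed Riemannian $n$-manifolds $M_i$ with sectional curvature at least $-1$ converge in the Gromov-Hausdorff sense to $X$. A subsequence defines an integer-valued function $F$ on $X$ which conjecturally governs the limits of the intrinsic volumes of $M_i$. Alesker, Katz and Prosanov treated the case of surfaces. We work in all dimensions and show that under any collapse the scalar curvature measures converge to $4\pi F\ch^{n-2}$. For $V_{n-4}$, and for all intrinsic volumes if the curvature operators are bounded below, we prove (1) the conjectured uniform bound; (2) convergence in the absence of collapse; (3) the conjectured limit formula when $X$ is smooth or the set $\{F\ne0\}$ has small dimension. As an application, manifolds with almost non-negative curvature operator have non-negative Euler characteristic.
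\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and overview.}
\begin{paragraphlist}
\item The intrinsic volume $V_j(M)$ of a closed Riemannian manifold $M^n$ is the total mass of the Lipschitz-Killing measure $\Lambda_j(M)$. This measure is zero for odd $n-j$. For $j=n-2k$ its density is a multiple of the trace of $R^k$, the $k$th power of the curvature tensor (see Section \ref{S:forms}). In particular $\Lambda_n=vol$, $\Lambda_{n-2}=\frac1{4\pi}Sc\cdot vol$, and $V_0=\chi$.

\item Let $\{M_i^n\}$ be closed connected manifolds with $sec\geq-1$ converging in the Gromov-Hausdorff (GH) sense to a compact Alexandrov space $X$. We fix Borel GH-approximations $\pi_i\colon M_i\to X$. Convergence of measures on $M_i$ means weak convergence of their images under $\pi_i$.

After passing to a subsequence there is a function $F\colon X\to\ZZ$, constant on each stratum of the extremal stratification, such that
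\begin{equation}\label{E:F}
F(x)=\lim_{i\to\infty}\chi(\bar B(x_i,r))
\end{equation}
for every $x\in X$, every sufficiently small $r>0$ and all $x_i\to x$. This was announced by Petrunin and proved by Fujioka \cite[Appendix A]{F}. We always assume that such a subsequence has been chosen. If $\dim X=n$ then $F\equiv1$ \cite{AKP,F}. For surfaces, Alesker, Katz and Prosanov \cite{AKP} constructed $F$ as a nearby cycle, classified it, and deduced that $\chi(M_i)=\int_XF\,d\chi$.

\item The interest of $F$ comes from three conjectures stated by Alesker in a joint project with Petrunin \cite[3.1, 3.3, 4.10]{A1}.

(A) $|V_j(M)|$ is bounded in terms of the dimension, a lower bound on the sectional curvature and an upper bound on the diameter.

(B) If $\dim X=n$ then $V_j(M_i)$ has a limit which depends only on $X$.

(C) In general $V_j(M_i)\to\sum_SF(S)V_j(S)$. Here $S$ runs over the strata of $X$, and the $V_j(S)$ are suitable numbers, equal to the Hausdorff measure $\ch^j(S)$ when $j\geq\dim S$.

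\item For the volume these statements follow from \cite{BGP}. For the Euler characteristic they are due to Gromov \cite{G}, Perelman (the stability theorem) and Fujioka \cite{F}. For the total scalar curvature, (A) is due to Petrunin \cite{P1} and (B) to Lebedeva and Petrunin \cite{LP}. Alesker \cite{A2} verified (C) for shrinking the fibers of a fixed Riemannian submersion. To our knowledge (C) was open for the total scalar curvature when $n\geq3$, and (A) and (B) were open for every $0<j\leq n-4$ with $n-j$ even.
\end{paragraphlist}

\subsection{The main results.}
\begin{paragraphlist}
\item Our curvature assumption is the following.
\begin{center}
$(*_k)$\quad Either $k\leq2$ and $sec\geq-1$, or the curvature operator is $\geq-1$.
\end{center}
\begin{theorem}\label{T:bound}
Let $M^n$ be closed and connected, of diameter at most $D$, and satisfy $(*_k)$ with $2k\leq n$. Then for every ball
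$$\int_{B(p,r)}|R^k|\leq C(n,D)\,r^{n-2k}.$$
In particular $|V_{n-2k}(M)|\leq C(n,D)$.
\end{theorem}

In the next three theorems the $M_i$ satisfy $(*_k)$, and $j=n-2k\geq0$.

\begin{theorem}\label{T:collapse}
Assume that $\ch^{j+2}(\{F\neq0\})=0$; this holds if $\dim X\leq j+1$. Then $\Lambda_j(M_i)\to F\,\ch^j$. In particular
$$V_j(M_i)\to\sum_{S:\,F(S)\neq0}F(S)\,\ch^j(S).$$
\end{theorem}
\begin{theorem}\label{T:nocollapse}
If $\dim X=n$ then $\Lambda_j(M_i)$ converges to a measure which depends only on $X$.
\end{theorem}
\begin{theorem}\label{T:smooth}
If $X$ is a closed Riemannian manifold, of any dimension, then $F$ is constant and $\Lambda_j(M_i)\to F\,\Lambda_j(X)$.
\end{theorem}

\item For $k=1$ the hypothesis of Theorem \ref{T:collapse} holds for every collapse. This gives the formula predicted in \cite[Remark 4.11(4)]{A1}.
\begin{corollary}
If $sec(M_i)\geq-1$, $n\geq2$ and $\dim X<n$, then $Sc\cdot vol_{M_i}\to4\pi F\,\ch^{n-2}$.
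\end{corollary}
Together with the known cases, our theorems prove (A) and (B) for $n\leq6$, and for all $n$ under a lower bound on the curvature operator. For $n\leq4$ the limit of every intrinsic volume is now determined by $(X,F)$.

\item We also obtain a restriction on the functions $F$ which may occur.
\begin{theorem}\label{T:sign}
If $n\leq5$, or if the curvature operators of the $M_i$ are $\geq-1$, then $F\geq0$.
\end{theorem}
Taking $X$ to be a point and rescaling, we get the following answer to a question of Herrmann, Sebastian and Tuschmann \cite{HST}. It was known under additional curvature hypotheses \cite{Cai,HZ}.
\begin{corollary}
There is $\eps(n)>0$ such that every closed connected $n$-manifold with curvature operator $\geq-\eps(n)/diam^2$ has $\chi\geq0$.
\end{corollary}

\item We do not prove the conjectures in full. The case $k\geq3$ under a sectional bound alone remains open, because the positivity we use fails there \cite{Ger}. So does (C) for a collapse to a singular space when $\ch^{j+2}(\{F\ne0\})>0$. In particular we do not construct the numbers $V_j(S)$ for $0<j<\dim S$.
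\end{paragraphlist}

\subsection{Organization of the paper.}
Section \ref{S:forms} contains the algebra and the basic integral identity. In Section \ref{S:bounds} we prove Theorem \ref{T:bound}. In Section \ref{S:limits} we introduce measures on $X$ and relate them to $F$. The remaining theorems are proved in Section \ref{S:proofs}.

\subsection{Relation to the work of Petrunin and Lebedeva.}
For $k=1$, Theorem \ref{T:bound} is Petrunin's theorem \cite{P1} and Theorem \ref{T:nocollapse} is contained in \cite{LP}. Recent refinements of \cite{P1}, such as \cite{GLL,JL,Li}, concern the scalar curvature. Induction over level sets of distance functions is Petrunin's idea. We add a conformal change which gives the level sets a lower curvature bound. Slicing and Gauss-Bonnet are also central in \cite{LP}, but the DC-calculus used there is replaced here by a moment argument. Our integrands are variants of the Mathai-Quillen form \cite{MQ}. Averaged distance functions go back to \cite{OS}, and the comparison of nested neighborhoods in Lemma \ref{L:tube} follows \cite{AKP}.

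\section{Double forms.}\label{S:forms}
The main result of this section is the integration by parts formula of Lemma \ref{L:parts}.

\subsection{Positivity.}
A double form of bidegree $(a,b)$ on an $n$-dimensional Euclidean space is an element of $\bigwedge^a\otimes\bigwedge^b$. Double forms are multiplied slot by slot. For $T$ of bidegree $(n,n)$, let $[T]$ be its value on $(e_1\wedge\dots\wedge e_n,e_1\wedge\dots\wedge e_n)$, where the basis is orthonormal. The metric $g$ has bidegree $(1,1)$. The curvature tensor $R$ has bidegree $(2,2)$ and equals $g^2/2$ on the unit sphere. Put $\hat R=R+g^2/2$. Then
$$\Lambda_j=(2\pi)^{-k}\frac{[R^kg^j]}{k!\,j!}\,vol,\qquad j=n-2k.$$

Consider the span of the forms $P\otimes P$ with $P$ a decomposable $m$-covector. It contains all symmetric forms if $m=1$ and all curvature tensors if $m=2$. These spans are closed under products and Hodge duality. An element $T$ of the span is determined by its values $T(P,P)$ on decomposable $P$. We write $T\geq0$ if these values are non-negative, and put $\tr T=[Tg^{n-m}]/(n-m)!$.

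\begin{lemma}\label{L:pos}
(1) Under $(*_k)$ we have $\hat R^a\geq0$ for $a\leq k$. If $T\geq0$, and $S\geq0$ has bidegree $(1,1)$, then $ST\geq0$.
\newline
(2) If $T\geq0$ then $|T|\leq C\tr T$.
\newline
(3) For each $\eta>0$ there is $C_\eta$ such that for $T\geq0$ and every covector $|\xi|\leq1$
$$|(\xi\otimes1)T|\leq\eta|T|+C_\eta\tr((\xi\otimes\xi)T).$$
\end{lemma}
{\bf Proof.} (1) The value of $\hat R^2$ on a 4-plane is a positive multiple of the Gauss-Bonnet integrand of the restriction of $\hat R$. By Milnor's theorem \cite{Ch} it is non-negative when the sectional curvatures of $\hat R$ are. If the curvature operator of $\hat R$ is non-negative then $\hat R=\sum\omega\otimes\omega$, and $\hat R^a$ is again a sum of squares (this is Kostant's observation). For the last claim write $S=\sum\xi\otimes\xi$ and use $((\xi\otimes\xi)T)(P,P)=T(\iota_\xi P,\iota_\xi P)$.

(2) The trace is a multiple of the mean value of $T(P,P)$. So it is positive for non-zero $T\geq0$, and compactness applies.

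(3) By compactness it is enough to show that $\tr((\xi\otimes\xi)T)=0$ implies $(\xi\otimes1)T=0$. The Hodge dual $T^*\geq0$ vanishes on planes containing $\xi$. By the first derivative test $T^*(\xi\wedge P,v\wedge P)=0$ for decomposable $P$ and all $v$. Thus the value of $T^*$ on $v_1\wedge\dots\wedge v_{n-m}$ does not change when multiples of $\xi$ are added to the $v_a$. Hence $T^*$ is pulled back from $\xi^\perp$, which is the claim. \qed

\subsection{Integration by parts.}
For a smooth function $\psi$ on $M^n$ put
$$Z_m(\psi)=\sum_{2a+b=m}\frac{R^a(\nabla^2\psi)^b}{a!\,b!}.$$
For a list of functions $\alpha=(\alpha_1,\dots,\alpha_p)$ write $d\alpha=d\alpha_1\wedge\dots\wedge d\alpha_p$. Given two lists $\alpha,\beta$ of length $p$, define the measure
$$\omega_\psi(\alpha;\beta;j)=(2\pi)^{-m/2}e^{-|\nabla\psi|^2/2}\,\frac{[(d\alpha\otimes d\beta)Z_m(\psi)g^j]}{j!}\,vol,\qquad m=n-p-j.$$
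It is zero by convention if $j<0$ or $m<0$. We call $m$ its {\itshape order} and $p+j$ its {\itshape level}. Empty lists are omitted, so that $\Lambda_j=\omega_0(j)$. The derivative with respect to $\psi$ in the direction of a function $h$ is denoted by $\pt_h$.

\begin{lemma}\label{L:parts}
Let $\alpha$ have length $p$, let $\beta=(\beta_0,\dots,\beta_p)$, and let $\beta^b$ be $\beta$ with $\beta_b$ deleted. For compactly supported $\phi$,
\begin{multline}\label{E:parts}
\sum_b(-1)^b\pt_{\beta_b}\int\phi\,\omega_\psi(\alpha;\beta^b;j)+\int\phi\,\omega_\psi(\psi,\alpha;\beta;j-1)\\+\frac1{\sqrt{2\pi}}\int\omega_\psi(\phi,\alpha;\beta;j)=0.
\end{multline}
\end{lemma}
{\bf Proof.} Let $d^\nabla$ act on the first slot, let $\iota$ be contraction with $\nabla\psi$ in the second slot, and put $W=e^{-|\nabla\psi|^2/2}$. We have $d^\nabla R=d^\nabla g=0$ and
$$d^\nabla(1\otimes dh)=\nabla^2h,\quad d^\nabla\nabla^2\psi=-\iota R,\quad dW\otimes1=-W\iota\nabla^2\psi,\quad\iota g=d\psi\otimes1.$$
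Hence $d^\nabla(WZ_{m-1})=-W\iota Z_m$. The Stokes formula for $\phi(d\alpha\otimes d\beta)WZ_{m-1}g^j$ says that the integral of $W$ times
\begin{multline*}
[(d\phi\wedge d\alpha\otimes d\beta)Z_{m-1}g^j]+\phi\sum_b(-1)^b[\nabla^2\beta_b(d\alpha\otimes d\beta^b)Z_{m-1}g^j]\\+(-1)^{p+1}\phi[(d\alpha\otimes d\beta)(\iota Z_m)g^j]
\end{multline*}
is zero. The form $(d\alpha\otimes d\beta)Z_mg^j$ vanishes, since its second degree is $n+1$. Applying $\iota$ to it shows that the last term equals
$$-\phi\sum_b(-1)^b\langle\nabla\psi,\nabla\beta_b\rangle[(d\alpha\otimes d\beta^b)Z_mg^j]+j\phi[(d\psi\wedge d\alpha\otimes d\beta)Z_mg^{j-1}].$$
It remains to use $\pt_h(WZ_m)=W(\nabla^2h\,Z_{m-1}-\langle\nabla\psi,\nabla h\rangle Z_m)$. \qed

\medskip
A special case is
\begin{equation}\label{E:ray}
\frac d{ds}\int\phi\,\omega_{s\psi}(j)=-s\int\phi\,\omega_{s\psi}(\psi;\psi;j-1)-\frac1{\sqrt{2\pi}}\int\omega_{s\psi}(\phi;\psi;j).
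\end{equation}
When $S=\nabla^2\psi+\lambda g\geq0$, we put $\hat Z_m=\sum_{2a+b=m}\hat R^aS^b/(a!\,b!)$. Under $(*_k)$ every summand is non-negative for $m\leq2k+1$. Only such orders will occur.

\begin{lemma}\label{L:mixed}
Let $|\nabla\psi|\leq1$, $\lambda\geq1$, $S\geq0$ and $\phi\geq0$. Then
$$\int\phi\tr\hat Z_m\leq e^{1/2}\!\int\phi\tr Z_m(0)+C\sum_{m'<m}\lambda^{m-m'-1}\!\int(\lambda\phi+|d\phi|)\tr\hat Z_{m'}.$$
\end{lemma}
{\bf Proof.} For $0\leq s\leq1$ the form $Z_m(s\psi)$ differs from the non-negative form $\sum\hat R^a(sS)^b/(a!\,b!)$ by at most $C\sum_{m'<m}\lambda^{m-m'}\tr\hat Z_{m'}$. So the first term on the right of (\ref{E:ray}) is non-positive up to an allowed error, and the second term is an allowed error. Integrate over $[0,1]$. \qed

\subsection{Slices.}
For a submersion $f=(f^1,\dots,f^l)$ put
$$\mathsf e_\psi=(2\pi)^{-l/2}\int_{\RR^l}\omega_{\psi+\xi\cdot f}(f;f;0)\,d\xi.$$
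Apply (\ref{E:parts}) with $\alpha=f$, $\beta=(h,f)$, $j=0$ and integrate over $\xi$. The $\xi$-derivatives drop out, and we get
\begin{equation}\label{E:slice}
\pt_h\int\phi\,\mathsf e_\psi=-(2\pi)^{-(l+1)/2}\int_{\RR^l}d\xi\int\omega_{\psi+\xi\cdot f}(\phi,f;h,f;0).
\end{equation}

\begin{lemma}\label{L:GB}
(1) We have $\int\phi\,\mathsf e_\psi=\int_{\RR^l}dy\int_{f^{-1}(y)}\phi\,\omega_\psi(0)$, where $\omega_\psi(0)$ is computed in the induced metric of $f^{-1}(y)$.
\newline
(2) Let $L=\{\psi\leq c\}$ be a compact regular sublevel set. If $\phi$ is supported in its interior and equals $1$ near the critical points in $L$, then $\int_L\phi\,\omega_{s\psi}(0)\to\chi(L)$ as $s\to\infty$.
\end{lemma}
{\bf Proof.} (1) After translating $\xi$ we may assume that $\nabla\psi$ is tangent to the slice at the given point. Then $\nabla^2\psi$ restricts to the Hessian on the slice. Let $(G_{ab})$ be the inverse Gram matrix of the $df^a$. The Gaussian mean of $\exp(\sum\xi_a\nabla^2f^a)$ is $\exp(\frac12\sum G_{ab}\nabla^2f^a\nabla^2f^b)$. By the Gauss equation, $R+\frac12\sum G_{ab}\nabla^2f^a\nabla^2f^b$ restricts to the curvature of the slice. Now use the coarea formula.

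(2) By (\ref{E:parts}) the integral does not change when $\psi$ is perturbed to a Morse function inside $\{\phi=1\}$. In the limit each critical point then contributes the sign of the determinant of its Hessian. \qed

\section{Integral bounds.}\label{S:bounds}
In this section we prove Theorem \ref{T:bound} by induction on $n$.

\subsection{Semiconcave functions.}
By Greene and Wu \cite{GW}, a semiconcave function can be approximated uniformly on compact sets by smooth functions, with arbitrarily small loss in the local Lipschitz bound and in the local upper Hessian bound. We call these approximations smoothings. If $\nabla^2h\leq\lambda g$ along a geodesic of length $s$ from $z$ to $z'$ with unit initial vector $v$, then
\begin{equation}\label{E:concave}
dh(v)\geq\frac{h(z')-h(z)}s-\frac{\lambda s}2.
\end{equation}
In particular, if $h$ has oscillation at most $\eps$ on $\bar B(z,s)$, then $|\nabla h(z)|\leq\eps/s+\lambda s/2$.

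Let $(M_i,x_i)\to(X,x)$, where $X$ is not a point, and fix $K,\eps>0$. Since $(r^{-1}X,x)$ converges to a cone as $r\to0$, for small $r$ and then large $i$ we have
\begin{equation}\label{E:cone}
\big|\,|x_iz|+dist(z,S(x_i,Kr))-Kr\big|\leq\eps r\quad\mbox{on }B(x_i,Kr).
\end{equation}

\subsection{Annuli.}
\begin{lemma}\label{L:annulus}
Assume Theorem \ref{T:bound} in dimension $n-1$. Let $(M_i^n,x_i)\to(X,x)$ be closed connected manifolds satisfying $(*_k)$, with $2k<n$. Then for every small $r$ the integrals of $\tr\hat R^k$ over $\{r\leq|x_iz|\leq2r\}$ are bounded as $i\to\infty$.
\end{lemma}
{\bf Proof.} We may assume that $X$ is not a point. Take $K=10$ and a small universal $\eps$ in (\ref{E:cone}), and rescale so that $r=1$. Let $f$ and $u$ be smoothings of the distances from $x_i$ and from $S(x_i,10)$. On $\{1/3<|x_iz|<4\}$ we have
$$|\nabla f|,|\nabla u|\leq2,\qquad\nabla^2f,\nabla^2u\leq5g,\qquad\langle\nabla f,\nabla u\rangle\leq-1/2.$$
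For the last inequality, (\ref{E:cone}) and (\ref{E:concave}) show that $\nabla(f+u)$ is small, and moving towards $x_i$ shows that $|\nabla u|\geq0.9$. In particular $|\nabla f|\geq1/4$. Let $L=\{f=t\}$ with $t\in[1/2,3]$. It is a closed hypersurface.

\underline{Step 1.} The number of components of $L$ and their intrinsic diameters are bounded. Indeed, let $y,y'\in L$ be closer than a small universal constant. Push the points of a shortest path $yy'$ to $L$, by the flow of $\nabla f$ where $f<t$ and by the flow of $\nabla u$ where $f>t$. Along these flows $f$ changes at a rate at least $1/16$, and in time $\tau$ lengths grow by a factor at most $e^{5\tau}$. We obtain a path in $L$ of length at most $C|yy'|$. The claim now follows from the Bishop-Gromov covering bound.

\underline{Step 2.} On $TL$ put $P=5g-\nabla^2f\geq0$. Then
$$R_L=R+\frac{(5g-P)^2}{2|\nabla f|^2},\qquad\nabla_L^2u=\nabla^2u-\frac{\langle\nabla u,\nabla f\rangle}{|\nabla f|^2}(5g-P)\leq45g-\frac P8.$$
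Let $c=1000$. The curvature $\tilde R$ of the metric $e^{2cu}g|_L$ satisfies
$$e^{-2cu}\tilde R=R_L-g\Big(c\nabla_L^2u-c^2du\otimes du+\frac{c^2}2|\nabla_Lu|^2g\Big).$$
The coefficient of $gP$ in $R_L$ is at least $-80$, and $c/8>81$. Hence for a universal $C$
$$Q:=e^{-2cu}\tilde R+Cg^2=\hat R+P^2/8+gP+g^2+Q',$$
where $Q'$ is a sum of products of two non-negative $(1,1)$-forms. So the new metric satisfies $(*_k)$ after a universal rescaling, and it is uniformly bi-Lipschitz to $g|_L$. By Step 1 and the induction hypothesis, $\int_L\tr Q^k\leq C$. All terms in the expansion of $Q^k$ are non-negative by Lemma \ref{L:pos}. Therefore the restrictions to $L$ satisfy
\begin{equation}\label{E:level}
\int_L|\hat R^aP^b|\leq C\qquad\mbox{for }2a+b\leq2k.
\end{equation}

\underline{Step 3.} Let $\phi\geq0$ be a function of $f$ supported in $\{1/2<f<3\}$ and equal to $1$ on the annulus. For $k'\leq k$, integrate (\ref{E:ray}) with $\psi=f$ and $j=n-2k'$ over $s\in[0,\infty)$. The left hand side gives $-\int\phi\,\Lambda_j$. Both terms on the right contain the factor $df\otimes df$, so they involve only the restrictions of $R$ and $\nabla^2f$ to the level sets. They decay like Gaussians in $s$, and they are bounded by (\ref{E:level}) and the coarea formula. Finally, $\int\phi\tr\hat R^k$ is a linear combination of these integrals $\int\phi\,\Lambda_j$. \qed

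\subsection{Proof of Theorem \ref{T:bound}.}
For $k=0$ this is Bishop's inequality, which also starts the induction. Since $R^k$ is a combination of the forms $\hat R^{k'}g^{2k-2k'}$, it is enough to prove the bound for $\mu=\tr\hat R^k\,vol$ and $r\leq1$.

Let $j=n-2k\geq1$. Suppose that
$$\Theta_i=\sup_{p,\,r\leq1}r^{-j}\mu_i(B(p,r))$$
tends to infinity along a sequence of manifolds. Each $\Theta_i$ is finite. Choose a ball $B(p_i,r_i)$ realizing at least $\Theta_i/2$, rescale it to radius $1$, and put $\nu_i=\mu_i/(\Theta_ir_i^j)$. In the rescaled metric
$$\nu_i(B(p_i,1))\geq1/2,\qquad\nu_i(B(y,s))\leq s^j\ \ (s\leq1),\qquad\nu_i\leq\Theta_i^{-1}\tr\hat R^k\,vol.$$
Pass to a pointed limit $(X,\nu)$. By the second inequality $\nu$ has no atoms. By the third one and Lemma \ref{L:annulus}, every point of $X$ has a punctured neighborhood of measure zero. So $\nu=0$, which contradicts the first inequality.

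Now let $n=2k$. The total mass of $\mu$ is a linear combination of $\chi(M)$ and of the integrals already estimated. By Gromov's theorem \cite{G}, $|\chi(M)|\leq C(n,D)$. \qed

\begin{corollary}\label{C:mixed}
Let $M$ be as in Theorem \ref{T:bound}. Let $r\leq1$, and let $|\nabla\psi|\leq1$ and $S=\nabla^2\psi+g/r\geq0$ on $B(p,2r)$. Then $\int_{B(p,r)}\tr\hat Z_m\leq C(n,D)\,r^{n-m}$ for $m\leq\min(2k+1,n)$.
\end{corollary}
{\bf Proof.} Use Lemma \ref{L:mixed} and induction on $m$, with nested cutoffs satisfying $|d\phi|\leq C/r$. \qed

\section{Measures on the limit space.}\label{S:limits}
The main result of this section is Lemma \ref{L:tube}, which recovers $F$ from curvature integrals. Let $M_i\to X$ satisfy $(*_k)$. If $X$ is a point then Theorems \ref{T:collapse} and \ref{T:smooth} follow from Theorem \ref{T:bound}. So we assume that $N=\dim X\geq1$.

Limits in $i$ are taken along a fixed free ultrafilter. For functions $u_i$ bounded in $L^1$, we write $\lim u_i$ for the limit of the measures $u_i\,vol$. For $U\subset X$ put $U_i=\pi_i^{-1}(U)$. We use \cite{BGP,P2} for basic facts on Alexandrov spaces.

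\subsection{Test functions.}
For a ball $B\subset X$ let $\sigma$ be the normalized measure $\ch^N$ on $B$, and put $\rho_B(x)=\int|qx|^2d\sigma(q)>0$. Choose probability measures $\sigma_i\to\sigma$ on $M_i$ whose supports converge to $\bar B$. The {\itshape lift} of $\rho_B$ is a smoothing of $\int|qz|^2d\sigma_i(q)$ with errors tending to zero. The lifts are uniformly semiconcave, and $|\nabla\sqrt{\rho_B}|\leq1+o(1)$.

A {\itshape test function} is a smooth function of finitely many $\rho_B$, lifted by the same formula. We use the same letter for a test function and its lifts. Test functions are dense in $C(X)$ and provide cutoffs.

A {\itshape mixed form} of order $m$ is a product $T=R^a\nabla^2\alpha_1\cdots\nabla^2\alpha_b$, where $2a+b=m$ and the $\alpha$'s are test functions. Given finitely many test functions, let $\psi_0=-c\sum\rho_B$, the sum being over the balls involved. For small $c$ and large $\lambda$ we have $|\nabla\psi_0|\leq1$, $S=\nabla^2\psi_0+\lambda g\geq g$, and $\pm\nabla^2\alpha\leq CS$. Each mixed form built from these functions is then a difference of two non-negative forms bounded by $C\hat Z_m$. We say that $\psi_0$ {\itshape dominates} the functions. By Corollary \ref{C:mixed},
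\begin{equation}\label{E:growth}
(\lim|T|)(B(x,r))\leq C_T\,r^{n-m}.
\end{equation}

So for test functions the measures $\omega_\psi(\alpha;\beta;j)$ and $\mathsf e_\psi$ have limits, denoted by $\Omega_\psi(\alpha;\beta;j)$ and $\mathsf E_\psi$. A limit of level $q$ vanishes on $\ch^q$-null sets. The same bounds hold for the derivatives with respect to $\psi$. Hence the limits depend smoothly, in total variation, on linear parameters in $\psi$, and (\ref{E:parts})--(\ref{E:slice}) pass to the limit.

\subsection{Charts.}
Let $\Sigma_l$ be the set of $x\in X$ with $T_xX=\RR^l\times C$, where the cone $C$ contains no line. We call $\RR^l$ the {\itshape axis} at $x$. A direction lies in the axis exactly when it has an opposite direction. This can be tested by comparison angles, so the sets and functions defined below by means of the axis are Borel.

\begin{lemma}\label{L:frame}
Let $x\in\Sigma_l$, let $e_1,\dots,e_l$ be an orthonormal basis of the axis, and let $\eps>0$. Consider finitely many functions $\alpha$, each being a test function or $|q\,\cdot|^2$ with $q$ joined to $x$ by a unique shortest path. Then each $d_x\alpha$ is linear on the axis. Moreover $x$ has a neighborhood $U$, independent of the sequence, such that for large $i$ every $z\in U_i$ carries orthonormal vectors $e_a(z)$ with
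$$|d\alpha(e_a(z))-d_x\alpha(e_a)|<\eps$$
whenever $\alpha$ is differentiable at $z$.
\end{lemma}
{\bf Proof.} Almost every $q$ is joined to $x$ by a unique shortest path \cite{OS}, so linearity follows from the first variation formula. By the chain rule we may assume that the $\alpha$'s are semiconcave. Choose points $q^{\pm a}$ at a small distance $s$ from $x$ which approximate $\pm se_a$ in the tangent cone. For $z$ close to $x$, let $v^{\pm a}$ be directions from $z$ to the lifts of these points. By Toponogov comparison $v^{-a}$ is close to $-v^a$, and the $v^a$ are almost orthonormal. By (\ref{E:concave}), $d\alpha(v^{\pm a})\geq\pm d_x\alpha(e_a)-\eps/10$. Orthonormalize the $v^a$. \qed

\begin{definition}
A {\itshape $\delta$-chart} of rank $l$ on an open set $U$ consists of functions $f^{\pm1},\dots,f^{\pm l}$ of the form $\sqrt{\rho_B}$ with the following property. For large $i$, at each point of $U_i$ there are orthonormal vectors $e_a$ with $|\nabla f^{\pm a}\mp e_a|\leq\delta$. We write $f=(f^1,\dots,f^l)$. The chart is {\itshape adapted} at $x\in U\cap\Sigma_l$ if $d_xf$ is $(1+\delta)$-bi-Lipschitz on the axis.
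\end{definition}

We always take $\delta$ smaller than a constant depending on $n$. Each $x\in\Sigma_l$ lies in $\delta$-charts of all ranks $\leq l$, and the one of rank $l$ can be taken adapted at $x$. To see this, apply Lemma \ref{L:frame} to tiny balls around points lying nearly in the directions $\mp e_a$. The balls and the sets $U$ can be chosen from a countable family.

The next lemma is a form of the known rectifiability of the sets $\Sigma_l$ \cite{LN}. It shows that $\ch^q(\Sigma_l)=0$ for $q>l$.

\begin{lemma}\label{L:rect}
Let a $\delta$-chart $f$ be adapted at all points of a Borel set $Y\subset\Sigma_l$. Let $\beta$ be a linear combination of functions as in Lemma \ref{L:frame}, such that $d_y\beta$ has norm at most $\eps$ on the axis for all $y\in Y$. Then $Y$ is a countable union of Borel sets on which $f$ is $(1+2\delta)$-bi-Lipschitz and $\beta$ is $2\eps$-Lipschitz.
\end{lemma}
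{\bf Proof.} Let $Y_\eta$ be the set of points of $Y$ which are not $(l+1,\eta)$-strained. These sets exhaust $Y$ as $\eta\to0$. Points of $T_yX$ off the axis are $(l+1,\eta)$-strained for every $\eta$, and this condition is open. Hence $Y_\eta$ approaches $y$ only along the axis. So for each $y\in Y_\eta$ there is $s>0$ such that the required inequalities hold for the pairs $y,y'$ with $y'\in Y_\eta\cap B(y,s)$. Sort the points by rational $s$ and cut into sets of diameter less than $s$. \qed

\subsection{The function $F$ as a curvature integral.}
Fix a smooth $\theta\geq0$ on $\RR^l$ with $\int\theta=1$, supported in the ball of radius $1/100$. Fix also a smooth $\varphi\colon\RR\to[0,1]$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$.

\begin{lemma}\label{L:tube}
Let $f$ be a $\delta$-chart of rank $l\geq n-2k-1$ on $U\ni x$. Put
$$\psi=\sqrt{\rho_{B(x,\eps r)}},\qquad\Xi_{x,r}=\theta\big((f-f(x))/r\big)\,\varphi(\psi/r),$$
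where $\eps$ is a small constant depending on $n$. Then for all small $r$
$$\lim_{s\to\infty}\int\Xi_{x,r}\,d\mathsf E_{s\psi}=F(x)\,r^l.$$
\end{lemma}
{\bf Proof.} \underline{Step 1.} Let $i$ be large and $r/2\leq\psi(z)\leq8r$. Let $v$ be a direction from $z$ to a point which corresponds to $(1+\tau)z$ in $T_xX$, where $\eps\ll\tau\ll1$. Apply (\ref{E:concave}) to $\psi$, for which $\nabla^2\psi\leq Cg/r$ there, and to the $f^{\pm a}$. Since differentials at $x$ are homogeneous, for small $r$ we get
$$d\psi(v)\geq0.9,\qquad|df(v)|\leq|f(z)-f(x)|/|x_iz|+C\delta.$$
So $\psi$ has no critical points in this annulus. Where in addition $|f-f(x)|\leq r/100$, we have $|df(v)|\leq0.1$, and hence
\begin{equation}\label{E:regular}
|\nabla(s\psi+\xi\cdot f)|\geq(s+|\xi|)/10\qquad(s\geq0).
\end{equation}

\underline{Step 2.} Let $|y-f(x)|\leq r/100$. Put $B_t=\{\psi\leq t\}$ and $A_t=B_t\cap f^{-1}(y)$. By Step 1 the inclusions $A_r\subset A_{4r}$ and $B_r\subset B_{4r}$ are homotopy equivalences. So is $\bar B(x_i,r/2)\subset\bar B(x_i,2r)$, since the distance from $x_i$ has no critical points in between. Lifting the segment from $f(z)$ to $y$ orthogonally to the fibers of $f$ gives a map $B_r\to A_{4r}$. It fixes $A_r$ and is homotopic to the inclusion inside $B_{4r}$. In each of the chains
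$$\bar B(x_i,r/2)\subset B_r\subset\bar B(x_i,2r)\subset B_{4r},\qquad A_r\subset B_r\to A_{4r}\subset B_{4r},$$
any two consecutive maps compose to an isomorphism in homology. Hence all the maps are isomorphisms in homology, and $\chi(A_{4r})=F(x)$ by (\ref{E:F}).

\underline{Step 3.} By Lemma \ref{L:GB}, for fixed large $i$ we have $\int\Xi_{x,r}\,\mathsf e_{s\psi}\to F(x)r^l$ as $s\to\infty$. The form $d\Xi_{x,r}\wedge df$ is supported where (\ref{E:regular}) holds. So by (\ref{E:slice}) and Corollary \ref{C:mixed}, the $s$-derivative of this integral decays like a Gaussian, uniformly in $i$. Thus the two limits commute. \qed

\begin{lemma}\label{L:density}
Let a $\delta$-chart $f$ of rank $l$ be $2$-bi-Lipschitz on a Borel set $Y\subset U$. Let $\mu$ be a signed measure on $U$ with $|\mu|(B(x,r))\leq Cr^l$. Assume that $\int\Xi_{x,r}\,d\mu=c(x)r^l$ for all $x\in Y$ and small $r$. Then $f_*(\mu|_Y)$ has density $c\circ f^{-1}$ on $f(Y)$ with respect to Lebesgue measure.
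\end{lemma}
{\bf Proof.} For $\ch^l$-almost every $x\in Y$ we have $|\mu|(B(x,4r)\setminus Y)=o(r^l)$, by the density theorem \cite[2.10.19]{Fe}. On $Y$ we have $\Xi_{x,r}=\theta((f-f(x))/r)$. The measure $f_*(\mu|_Y)$ has a bounded density, and the Lebesgue differentiation theorem identifies it. \qed

\section{Convergence of intrinsic volumes.}\label{S:proofs}
In this section we prove Theorems \ref{T:collapse}--\ref{T:smooth} and \ref{T:sign}.

\subsection{The case of vanishing lower orders.}
In the next lemma $\Gamma$ is either $1$, or a bounded sequence of non-negative $(1,1)$-forms on $U_i$. The second option is needed only in Subsection \ref{Ss:smooth}.

\begin{lemma}\label{L:leading}
Let $m\leq2k$ and $p=n-m-\deg\Gamma\geq0$. Assume that on $U$ we have $\lim|T\Gamma|=0$ for all mixed forms $T$ of order less than $m$. Assume also that for all test functions $\psi$, with $W=e^{-s^2|\nabla\psi|^2/2}$,
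\begin{equation}\label{E:closed}
\frac d{ds}\lim W[Z_m(s\psi)\Gamma g^p]=-ps\lim W[(d\psi\otimes d\psi)Z_m(s\psi)\Gamma g^{p-1}].
\end{equation}
Put $\mu=\lim\tr(Z_m(0)\Gamma)$.
\newline
(1) We have $\mu\geq0$, and $\lim|T\Gamma|\leq C_T\mu$ for all mixed forms $T$ of order $m$.
\newline
(2) Let $f$ be a $\delta$-chart of rank $l$ on $U$. If $l>p$ then $\mu=0$. If $l=p$ and $\Gamma=1$ then $\mathsf E_0=(1+O(\delta))(2\pi)^{-m/2}\mu$.
\end{lemma}
{\bf Proof.} (1) Repeat the proof of Lemma \ref{L:mixed} using (\ref{E:closed}). All error terms now tend to zero. So whenever $|\nabla\psi|\leq1$ on $U_i$ and $S\geq0$, we get
\begin{equation}\label{E:dom}
0\leq\lim\tr(\hat Z_m\Gamma)\leq e^{1/2}\mu,
\end{equation}
however large $\lambda$ is. Apply this to a dominating function.

(2) We may assume that $m$ is even and $l\geq1$. Choose $\lambda$ with $P^{\pm a}=\lambda g-\nabla^2f^{\pm a}\geq0$. Apply (\ref{E:dom}) to
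$$\psi=-\frac1{2l\delta}\sum_a(f^a+f^{-a}),\qquad S=\frac1{2l\delta}\sum_a(P^a+P^{-a}).$$
Since $0\leq P^a\leq2l\delta S$, we get $\lim|T\Gamma|\leq C(n)\delta\mu$ for every product $T$ of order $m$ of factors $R$ and $\nabla^2f^a$ which contains at least one Hessian.

Complete the vectors $e_a$ of the chart to an orthonormal frame. For $|I|=p$ put
$$T^I=[(e^I\otimes e^I)\hat R^{m/2}\Gamma]/(m/2)!\geq0,$$
so that $\mu=\lim\sum_IT^I$. Integrate (\ref{E:closed}) with $\psi=f^a$ over $[0,\infty)$. The terms with Hessians are $O(\delta)\mu$, and $\int_0^\infty sW\,ds=1+O(\delta)$. Hence $\mu=\lim\sum_{I\ni a}T^I+O(\delta)\mu$, that is,
$$\lim\sum_{I\not\ni a}T^I=O(\delta)\mu\qquad(a=1,\dots,l).$$
If $l>p$ then every $I$ omits some $a$, so $\mu=0$. If $l=p$ then the only $I$ which omits no $a$ is $\{1,\dots,l\}$. For this $I$ the definition of $\mathsf e_0$ gives $\mathsf E_0=(2\pi)^{-m/2}\lim T^I+O(\delta)\mu$. \qed

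\medskip
{\bf Proof of Theorem \ref{T:collapse}.} Let $m\leq2k$ and $q=n-m$. Suppose that $\lim|T|=0$ for all mixed forms of order less than $m$. We claim that then
\begin{equation}\label{E:claim}
\lim\Lambda_q=F\,\ch^q.
\end{equation}
By (\ref{E:ray}), Lemma \ref{L:leading} applies with $\Gamma=1$ and $p=q$.

Let $l>q$. Near a point of $\Sigma_l$ there is a chart of rank $q+1$. By Lemma \ref{L:leading}(2), $\lim\Lambda_q$ vanishes there. The measures $\mathsf E_\psi$ of this chart have order $m-1$ and so are zero. Hence $F=0$ on $\Sigma_l$ by Lemma \ref{L:tube}. For $l<q$ both sides of (\ref{E:claim}) vanish on $\Sigma_l$, because $\ch^q(\Sigma_l)=0$.

Now take a $\delta$-chart of rank $q$. By (\ref{E:slice}), $\mathsf E_\psi$ does not depend on $\psi$. Lemmas \ref{L:rect}, \ref{L:tube} and \ref{L:density} give $\mathsf E_0=(1+O(\delta))F\ch^q$ on the set where the chart is adapted. Also $\mathsf E_0=(1+O(\delta))\lim\Lambda_q$ by Lemma \ref{L:leading}(2). Countably many such sets cover $\Sigma_q$ and $\delta$ is arbitrary, so (\ref{E:claim}) holds.

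We now let $m=0,1,\dots,2k$ in turn. If $m<2k$ is odd then $\Lambda_q=0$. If $m<2k$ is even then $q\geq j+2$, and $\lim\Lambda_q=0$ by (\ref{E:claim}) and the hypothesis. In both cases Lemma \ref{L:leading}(1) gives $\lim|T|=0$ in order $m$. So (\ref{E:claim}) holds for $q=j$. The limit is the same for all ultrafilters, hence the sequence converges. \qed

\subsection{A uniqueness statement.}
Let $f$ be a $\delta$-chart of rank $l$, and let $Y\subset\Sigma_l$ be the set where it is adapted. For a function $h$ as in Lemma \ref{L:frame}, define bounded Borel functions $h_a$ and $G_{ab}$ on $Y$ by the following equalities on the axis:
$$d_yh=\sum h_a(y)\,d_yf^a,\qquad|\cdot|^2=\sum G_{ab}(y)\,d_yf^a\,d_yf^b.$$
These functions depend on $X$ but not on the sequence.

\begin{definition}
The sequence is {\itshape horizontal} at level $q$ if for all such $f$ the limit measures of level $q$ satisfy, on $Y$,
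\begin{align}
\Omega_\psi(h,\alpha;\beta;p)&=\sum h_a\,\Omega_\psi(f^a,\alpha;\beta;p),\label{E:H1}\\
p\,\Omega_\psi(\alpha;\beta;p)&=\sum G_{ab}\,\Omega_\psi(f^a,\alpha;f^b,\beta;p-1).\label{E:H2}
\end{align}
\end{definition}

The measures are symmetric in the two lists, so (\ref{E:H1}) also applies to the second list.

\begin{proposition}\label{P:unique}
Let two sequences, possibly of different dimensions and with different ultrafilters, converge to $X$. Assume that each satisfies $(*_k)$ for some $k$ with $2k\geq\dim M_i-j$, and is horizontal at all levels $\geq j$. If their functions satisfy $F=cF'$ for a constant $c$, then $\Omega=c\,\Omega'$ at all levels $\geq j$.
\end{proposition}
{\bf Proof.} Put $\Delta=\Omega-c\,\Omega'$. We use descending induction on the level $q$. By the induction hypothesis the last term of (\ref{E:parts}) vanishes for $\Delta$. So (\ref{E:parts}) becomes an identity between measures, which can be restricted to Borel sets. On $\Sigma_l$ with $l<q$ all measures of level $q$ vanish. Let $l\geq q$, and fix $f$ and $Y$ as above, with $f$ a chart for both sequences. Fix also $\psi$.

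For Borel $Y'\subset Y$ the function $\xi\mapsto\Delta_{\psi+\xi\cdot f}(\alpha;\beta;p)(Y')$ on $\RR^l$ is smooth and has Gaussian decay, as do its derivatives. So it suffices to show that all its moments vanish. Suppose not, and let $t$ be the least degree of a non-zero moment, over all $Y'$ and all measures of level $q$. By (\ref{E:H1}) and (\ref{E:H2}), for some $Y'$ the form
$$\Theta(\zeta)=\sum_{|I|=|J|=q}\Big(\int(\zeta\cdot\xi)^t\,\Delta_{\psi+\xi\cdot f}(f^I;f^J;0)(Y')\,d\xi\Big)\,e_I\otimes e_J$$
is non-zero. It is symmetric in the two slots, and its coefficients are homogeneous polynomials of degree $t$ in $\zeta\in\RR^l$.

Take (\ref{E:parts}) with no factor $g$, with $\alpha=f^I$, $\beta=f^J$ and $|J|=|I|+1=q+1$. Integrating it against $(\zeta\cdot\xi)^{t+1}$ gives $\zeta\wedge\Theta=0$ in the second slot, and hence in the first.

If $t,q\geq1$, take (\ref{E:parts}) with one factor $g$, with $\alpha=f^I$, $\beta=f^J$ and $|J|=|I|+1=q$. Integrate it against $(\zeta\cdot\xi)^{t-1}$. The first sum gives moments of degree $t-2$, which vanish. In the second term the list begins with $\psi+\xi\cdot f$. The part coming from $\psi$ is a moment of degree $t-1$, which vanishes too. What remains is $\operatorname{div}\Theta=0$, where $\operatorname{div}=\sum_a\pt_{\zeta_a}\iota_a$ acts on the first slot. This equation is trivial if $t=0$ or $q=0$. Therefore
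$$0=\operatorname{div}(\zeta\wedge\Theta)+\zeta\wedge\operatorname{div}\Theta=(t+l-q)\,\Theta.$$

So $t=0$ and $l=q$. Then $\Theta$ is a multiple of $\mu(Y')$, where $\mu=\mathsf E_\psi-c\,\mathsf E'_\psi$. By (\ref{E:slice}) and the induction hypothesis, $\mu$ does not depend on $\psi$. Lemma \ref{L:tube} then gives $\int\Xi_{x,r}\,d\mu=(F(x)-cF'(x))r^l=0$. By Lemmas \ref{L:rect} and \ref{L:density}, $\mu$ vanishes on $Y$. This is a contradiction. \qed

\subsection{Non-collapsing sequences.}\label{Ss:nocollapse}
{\bf Proof of Theorem \ref{T:nocollapse}.} Here $F\equiv1$. By Proposition \ref{P:unique} it is enough to show that the sequence is horizontal at each level $q\geq\max(j,1)$. Let $m=n-q$, and let $\psi_0$ dominate the test functions under consideration. For a $(1,1)$-form $A$ put
$$E(A)=e^{-|\nabla\psi_0|^2/2}[A\,\hat Z_mg^{q-1}],\qquad\fm=\lim\tr\hat Z_m.$$
Then $E(A)\geq0$ for $A\geq0$. All the measures under consideration are absolutely continuous with respect to $\fm$.

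\underline{Step 1.} The form $\hat Z_m$ is a combination of the forms $Z_{m'}(\psi_0)g^{m-m'}$ with constant coefficients. So (\ref{E:parts}) with empty $\alpha$, and Corollary \ref{C:mixed} in orders up to $m+1$, give
\begin{equation}\label{E:div}
\Big|\int\phi\,E(\nabla^2\beta)+\int E(d\phi\otimes d\beta)\Big|\leq C\sup(|\phi||d\beta|)
\end{equation}
for all smooth $\phi,\beta$, with $C$ independent of $i$. Taking $\phi=1$, we see that $\int|E(\nabla^2\beta)|$ is bounded if $\beta$ is uniformly Lipschitz and semiconcave. It follows that
\begin{equation}\label{E:div2}
\Big|\int E(d\phi\otimes d\beta)\Big|\leq C_\beta\sup|\phi|
\end{equation}
when $\beta$ is a linear combination of test functions and squared distance functions. By smoothing for fixed $i$, this holds for all Lipschitz $\phi$.

\underline{Step 2.} Let $h$ be a test function, or the squared distance from a point joined to $\fm$-almost every point by a unique shortest path. Given $\eps>0$, split $Y$, up to an $\fm$-null set, into Borel sets $Y'$ on which the $h_a$ and $G_{ab}$ are $\eps$-close to constants $c_a$ and $c_{ab}$. Put $\beta=h-\sum c_af^a$. By Lemma \ref{L:rect} we may assume that $\beta=b\circ f$ on $Y'$, where $b\colon\RR^l\to\RR$ is $C\eps$-Lipschitz.

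Let $u=\beta-b\circ f$, and let $\phi_0\geq0$ be a cutoff supported in the chart. Apply (\ref{E:div2}) to $\phi=\phi_0\max(-s,\min(s,u))$. Since $|du-d\beta|\leq C\eps$, we get
$$\int_{|u|<s}\phi_0\,E(d\beta\otimes d\beta)\leq C\eps\int\phi_0\tr\hat Z_m+C_{\phi_0,\beta}\,s.$$
Recall that $u=0$ on $Y'$. Pass to the limit in $i$, let $s\to0$, and then let $\phi_0$ decrease to the indicator of a compact subset of $Y'$. This gives $\lim E(d\beta\otimes d\beta)\leq C\eps\fm$ on $Y'$. By Lemma \ref{L:pos}(3), for the mixed forms $T$ of order $m$ under consideration,
\begin{equation}\label{E:vertical}
\lim|(d\beta\otimes1)T|\leq\kappa(\eps)\,\fm\quad\mbox{on }Y',
\end{equation}
where $\kappa(\eps)\to0$ as $\eps\to0$. This proves (\ref{E:H1}).

\underline{Step 3.} Since $\dim X=n$, for small $s$ there is an $s$-separated set $\mathcal Q\subset X$ with at least $cs^{-n}$ points. By \cite{OS} and the Fubini theorem, after a small perturbation all its points are as in Step 2. For $z\in M_i$ the vectors $\log_zy$, $y\in\mathcal Q$, are bounded and $s/C$-separated, by Toponogov comparison. A slab $\{|\langle v,\cdot\rangle|\leq s\}$ with $|v|=1$ contains at most $Cs^{1-n}$ of them. Fix $s$ so small that $Cs^{1-n}<cs^{-n}$. Then, for large $i$ and almost every $z$, each unit covector at $z$ is a combination with bounded coefficients of the differentials of the functions $|y\,\cdot|^2$, $y\in\mathcal Q$.

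Apply Step 2 to all these functions, and denote the resulting functions $\beta$ by $\beta_y$. Near a point of $Y'$ take the frames $e_a(z)$ of Lemma \ref{L:frame}. On their span the $d\beta_y$ and the form $g-\sum c_{ab}df^a\otimes df^b$ are $O(\eps)$, while $df$ is invertible with bounded inverse. Hence a unit covector which annihilates the frame is, up to $O(\eps)$, a bounded combination of the $d\beta_y$. So $g-\sum c_{ab}df^a\otimes df^b$ is, up to $O(\eps)$, a sum of bounded terms each having a factor $d\beta_y$ in one of the slots. Now (\ref{E:vertical}) gives (\ref{E:H2}). \qed

\subsection{Collapse to a smooth manifold.}\label{Ss:smooth}
{\bf Proof of Theorem \ref{T:smooth}.} Here $X=\Sigma_N$ is a single stratum, so $F$ is constant. After a common rescaling, the constant sequence $X$ satisfies $(*_k)$. It has $F'\equiv1$ and is horizontal by Subsection \ref{Ss:nocollapse}. By Proposition \ref{P:unique} it remains to show that $\{M_i\}$ is horizontal at the levels $q\geq\max(j,1)$.

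\underline{Step 1.} Let $x\in X$ and $\rho=\rho_B$. Take an $\eps$-chart of rank $N$ at $x$. Adding to $\rho$ a bounded non-negative combination of its functions, we obtain a semiconcave function whose differential at $x$ is $O(\eps)$. By (\ref{E:concave}) its lifts have gradient $O(\eps)$ near $x$. Thus the gradients of test functions lie asymptotically in the span of the frames of Lemma \ref{L:frame}, and their scalar products converge uniformly to those on $X$. This proves (\ref{E:H1}).

If test functions $f^1,\dots,f^N$ are smooth local coordinates on $X$, put
$$\gamma=g-\sum G_{ab}(f)\,df^a\otimes df^b.$$
Up to a uniform $o(1)$, the form $\gamma$ is non-negative, does not depend on $f$, and annihilates the gradients of test functions. For (\ref{E:H2}) we must show that $\lim|T\gamma|=0$ for mixed forms $T$ of order $m=n-q$. For $q>N$ this follows from (\ref{E:growth}). We argue by induction on $m$. For $q\leq N$ it is enough to verify (\ref{E:closed}) with $\Gamma=\gamma$ and $p=q-1<N$, because Lemma \ref{L:leading} then gives the claim.

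\underline{Step 2.} Repeat the proof of Lemma \ref{L:parts} with the factor $\gamma$ inserted. The term with $d\phi$ tends to zero by the induction hypothesis. There are two new terms. One contains $\iota\gamma=o(1)$, and the other contains $d^\nabla\gamma\cdot Z_{m-1}(s\psi)$. So the difference of the two sides of (\ref{E:closed}), which does not depend on $f$, is bounded by
\begin{equation}\label{E:defect}
C\lim\Big(|\pt G|\,|Z_{m-1}(s\psi)|+\sum_a|\nabla^2f^a\,Z_{m-1}(s\psi)|\Big).
\end{equation}
This is zero if $m=0$. Otherwise define $E$ and $\fm$ as in Subsection \ref{Ss:nocollapse}, in order $m-1$ and for a function dominating $\psi$. We show that for every $x$ and small $r$ there are coordinates for which (\ref{E:defect}) is at most $Cr\fm$ near $x$, with $C$ independent of $r$. This will finish the proof.

Let $\rho^{\pm a}=\frac12\rho_B$, where $B$ is the ball of radius $r^2$ about $\exp_x(\pm re_a)$. Put
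$$f^a=(\rho^{-a}-\rho^a)/2r,\qquad w=\sum_a(\rho^a+\rho^{-a}).$$
On $B(x,r^2)\subset X$ the Hessians of the $\rho^{\pm a}$ are $g_X+O(r^2)$. So the $f^a$ are coordinates with $\pt G=O(r)$. Moreover $w=\bar w(f)$, where $\pt_a\bar w=O(r^2)$ and $\pt_a\pt_b\bar w=2NG_{ab}+O(r^2)$. On $M_i$, Hessian comparison gives
$$P^{\pm a}:=(1+Cr^2)g-\nabla^2\rho^{\pm a}\geq0,\qquad\nabla^2f^a=(P^a-P^{-a})/2r.$$
Put $\Pi=\sum_a\lim E(P^a+P^{-a})$. By Step 1 the gradient of the lift of $w-\bar w(f)$ tends to zero. Hence (\ref{E:div}), the chain rule and the induction hypothesis $\lim E(\gamma)=0$ give
$$\lim E(\nabla^2w)=\lim E(\nabla^2\bar w(f))=2N\lim E(g)+O(r^2)\fm+O(r)\Pi.$$
Therefore $\Pi\leq Cr^2\fm+Cr\Pi$, and so $\Pi\leq Cr^2\fm$. By Lemma \ref{L:pos}(2), (\ref{E:defect}) is at most $Cr\fm+C\Pi/r\leq Cr\fm$. \qed

\subsection{An application to the sign of $F$.}
{\bf Proof of Theorem \ref{T:sign}.} In both cases $(*_k)$ holds for some $k$ with $n\leq2k+1$. Suppose first that $X$ is a point, so that $F=\chi(M_i)$. We may assume that $n=2k$. Then $R^k$ is the sum of $\hat R^k\geq0$ and of terms whose integrals tend to zero by Theorem \ref{T:bound}. So $F\geq0$.

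Otherwise fix $x\in X$. Take $K$ large, then $r$ small, then $i$ large. Let $\psi$ be a smoothing of $Kr-dist(\cdot,S(x_i,Kr))$ on $B(x_i,10r)$. Then
$$|\nabla\psi|\leq2,\qquad S'=\nabla^2\psi+\frac2{Kr}\,g\geq0.$$
By (\ref{E:cone}), $\psi$ is close to the distance from $x_i$. By (\ref{E:concave}) applied to $-\psi$, we have $|\nabla\psi|\geq1/2$ on $\{r/2\leq\psi\leq8r\}$. As in Step 2 of Lemma \ref{L:tube}, $\chi(\{\psi\leq4r\})=F(x)$. Lemma \ref{L:GB}(2), formula (\ref{E:ray}) and Corollary \ref{C:mixed} now give, for $s\geq1$,
$$\Big|F(x)-\int\varphi(\psi/r)\,\omega_{s\psi}(0)\Big|\leq Ce^{-s^2/10},$$
with $C$ independent of $K,r,i$. The form $Z_n(s\psi)$ is the sum of the non-negative form $\sum\hat R^a(sS')^b/(a!\,b!)$ and of terms with a factor $g/(Kr)$ or $g^2$. By Corollary \ref{C:mixed} these terms contribute at most $Cs^n(1/K+r)$. Hence
$$F(x)\geq-Ce^{-s^2/10}-Cs^n(1/K+r).$$
Let $r\to0$, then $K\to\infty$, and then $s\to\infty$. \qed

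\begin{thebibliography}{99}
\bibitem{A1} S. Alesker, Some conjectures on intrinsic volumes of Riemannian manifolds and Alexandrov spaces. Arnold Math. J. 4 (2018), 1--17; arXiv:1611.09546.
\bibitem{A2} S. Alesker, On convergence of intrinsic volumes of Riemannian manifolds. arXiv:2105.12590.
\bibitem{AKP} S. Alesker, M. Katz, R. Prosanov, New invariants of Gromov-Hausdorff limits of Riemannian surfaces with curvature bounded below. arXiv:2204.13018.
\bibitem{BGP} Yu. Burago, M. Gromov, G. Perelman, A. D. Alexandrov spaces with curvature bounded below. Russian Math. Surveys 47 (1992), no. 2, 1--58.
\bibitem{Cai} J.-B. Cai, Euler characteristic of closed manifolds with almost nonnegative curvature operator. arXiv:2603.23932.
\bibitem{Ch} S.-S. Chern, On curvature and characteristic classes of a Riemann manifold. Abh. Math. Sem. Univ. Hamburg 20 (1955), 117--126.
\bibitem{Fe} H. Federer, Geometric measure theory. Springer, 1969.
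\bibitem{F} T. Fujioka, Euler characteristics of collapsing Alexandrov spaces. Arnold Math. J. (2024); arXiv:2206.15104.
\bibitem{GLL} J. Ge, C. Li, R. Li, Total scalar curvature under a curvature operator lower bound. arXiv:2609.19851.
\bibitem{Ger} R. Geroch, Positive sectional curvatures does not imply positive Gauss-Bonnet integrand. Proc. Amer. Math. Soc. 54 (1976), 267--270.
\bibitem{GW} R. Greene, H. Wu, $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions. Ann. Sci. \'Ecole Norm. Sup. 12 (1979), 47--84.
\bibitem{G} M. Gromov, Curvature, diameter and Betti numbers. Comment. Math. Helv. 56 (1981), 179--195.
\bibitem{HST} M. Herrmann, D. Sebastian, W. Tuschmann, Manifolds with almost nonnegative curvature operator and principal bundles. Ann. Global Anal. Geom. 44 (2013), 391--399.
\bibitem{HZ} T. Huang, P. Zhang, Schr\"odinger operators, integral curvature, and the Euler characteristic of Riemannian manifolds. arXiv:2601.12440.
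\bibitem{JL} Y. Jiang, N. Li, Curvature integral, volume ratio, bi-Lipschitz for spaces with curvature bounded below. arXiv:2609.29982.
\bibitem{LP} N. Lebedeva, A. Petrunin, Curvature tensor of smoothable Alexandrov spaces. Geom. Topol. 28 (2024), 3869--3907.
\bibitem{Li} N. Li, Bounding curvature measure on manifolds with singularities. arXiv:2606.08887.
\bibitem{LN} N. Li, A. Naber, Quantitative estimates on the singular sets of Alexandrov spaces. Peking Math. J. 3 (2020), 203--234.
\bibitem{MQ} V. Mathai, D. Quillen, Superconnections, Thom classes, and equivariant differential forms. Topology 25 (1986), 85--110.
\bibitem{OS} Y. Otsu, T. Shioya, The Riemannian structure of Alexandrov spaces. J. Differential Geom. 39 (1994), 629--658.
\bibitem{P1} A. Petrunin, An upper bound for the curvature integral. St. Petersburg Math. J. 20 (2009), 255--265.
\bibitem{P2} A. Petrunin, Semiconcave functions in Alexandrov's geometry. Surv. Differ. Geom. 11 (2007), 137--201.
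\end{thebibliography}

\end{document}
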